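# Dynamic Treatment Effects from a Single Trajectory: the Root-$n$ Threshold Is $d/\sqrt8$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the estimation of dynamic treatment effects from one sequence of episodes in which the state may respond to the entire past, in a way that is unknown and changes over time. We assume no stationarity, mixing or Markov property, only that the conditional density of the $d$-dimensional state is bounded above and below. When the treatment policy and the baseline outcome have Hölder smoothness $\alpha$ and $\beta$, we prove that the effects can be estimated at the root-$n$ rate if and only if $\max(\alpha,\beta)(\alpha+\beta)\ge d^2/4$. For $\alpha=\beta$ the threshold is $d/\sqrt8$. It lies strictly between the threshold $d/4$ for independent data and the threshold $d/2$ of the product-rate condition in double machine learning. Below it, we determine the minimax rate up to a factor smaller than $\sqrt{\log n}$. Our estimator runs in linear time, and above the threshold it is asymptotically equivalent to the $g$-estimator that knows the nuisance functions. Our lower bound shows that, even with an almost uniform state density, feedback can make a treatment with no effect indistinguishable from an i.i.d. randomized experiment with a positive effect.

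## 1 Introduction

Data on repeated treatments often come from one system that reacts to its own history. Past promotions change which customers arrive next, and past outcomes at a clinic change which patients are referred to it. The analyst rarely knows the form of this feedback or the length of its memory.

Lewis and Syrgkanis (2021) combined $g$-estimation (Robins, 1994, 2004) with double machine learning (DML; Chernozhukov et al., 2018) to obtain root-$n$ inference on dynamic effects. For a single series they assume a time-homogeneous linear Markov model, and they ask whether their stationarity conditions can be lifted with the help of online debiasing. We address the general form of that question: when is root-$n$ inference possible if the feedback is left unmodeled? For Hölder nuisance functions and noisy state transitions we give an exact answer.

| | Condition for the root-$n$ rate | If $\alpha=\beta=s$ |
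|---|---|---|
| Product-rate condition of DML | $\alpha\beta>d^2/4$ | $s>d/2$ |
| **Unknown feedback (necessary and sufficient)** | $\max(\alpha,\beta)(\alpha+\beta)\ge d^2/4$ | $s\ge d/\sqrt8$ |
| Independent data, higher-order methods | $(\alpha+\beta)^2>d^2/4$ | $s>d/4$ |

For twice differentiable nuisances, the three rows allow $d\le3$, $d\le5$ and $d\le7$. Our contributions are the following.

1. **An estimator for unknown feedback.** It uses martingale arguments alone, yet needs less smoothness than the product-rate condition. It makes a pilot fit of the rougher nuisance on the past, and learns the smoother nuisance from the future.
2. **A matching lower bound.** It holds for the effect at every lag, for binary treatments and outcomes, for state densities arbitrarily close to uniform, and for strictly stationary ergodic processes. In particular, no estimator retains the $d/4$ guarantee under feedback.
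3. **The minimax exponent at every smoothness level.** We obtain it for dynamic effects and for the average treatment effect with unknown propensity score.

Our work builds on the semiparametric theory for independent data. There, in the one-stage problem of Robinson (1988) and its relatives, higher-order influence functions and undersmoothed double cross-fitting reach the root-$n$ rate when $\alpha+\beta>d/2$ (Robins et al., 2008; Liu et al., 2017; Newey and Robins, 2018; McClean et al., 2024). Robins et al. (2009) proved that this threshold cannot be lowered for the average treatment effect. From this literature we take undersmoothing on separate folds, and the lower bound device of perturbing both nuisances by the same random signs.

Existing time-series versions of DML are first-order methods. The single-series theorem of Lewis and Syrgkanis requires every nuisance to have mean squared error $o(n^{-1/2})$, which for Hölder classes means $\min(\alpha,\beta)>d/2$. Later work relies on mixing (Ballinari and Wehrli, 2024; Yu et al., 2026) or on time reversibility (Ciganovic et al., 2026). These papers accommodate generic learners. We work with Hölder classes in fixed dimension in order to identify the statistical limit.

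Our work also relates to inference from adaptively collected data. Lin, Khamaru and Wainwright (2023) treat partially linear models with known assignment probabilities. Khamaru et al. (2021) and Lin, Ying et al. (2023) prove that adaptivity is costly in linear regression. Our nuisance smoother combines the reverse-time stochastic gradient pass of Jain et al. (2021) with a multilevel schedule like that of Krieg (2019). Its adjoint is a version of the $W$-decorrelation recursion of Deshpande et al. (2018).

Finally, covariate processes with bounded conditional densities are known in online learning as smoothed adversaries. Learning against them is about as easy as learning from independent data (Rakhlin et al., 2011; Haghtalab et al., 2021; Block et al., 2022). Our lower bound shows that estimating a causal parameter is polynomially harder.

## 2 A Dynamic Treatment Model with Noisy Feedback

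We observe consecutive episodes $(X_{i,1},T_{i,1},\dots,X_{i,m},T_{i,m},Y_i)$, $i=1,\dots,n$, with states $X_{i,t}\in[0,1]^d$, treatments $T_{i,t}\in\mathbb R^r$ and a final outcome $Y_i\in\mathbb R$. The episodes may be blocks of one series or units that arrive in sequence. Let $\mathcal F_i$ be generated by the first $i$ episodes. Let $\mathcal G_{i,t}$ be generated by $\mathcal F_{i-1}$ and by episode $i$ up to and including $X_{i,t}$.

**Assumption 1 (Structural nested mean model).** There are vectors $\psi_t^*$ and functions $p_t,g_t$, not depending on $i$, such that the peeled outcomes $U_{i,t}:=Y_i-\sum_{j\ge t}(\psi_j^*)'T_{i,j}$ satisfy
$$\mathbb E[T_{i,t}\mid\mathcal G_{i,t}]=p_t(X_{i,t}),\qquad \mathbb E[U_{i,t}\mid\mathcal G_{i,t},T_{i,t}]=g_t(X_{i,t}).$$

The second restriction is the one by which Lewis and Syrgkanis identify dynamic effects, with a nonparametric baseline $g_t$. Under sequential exogeneity, $\psi_t^*$ is the effect of the stage-$t$ treatment on the outcome with later treatments held fixed. For $m=1$ the model is partially linear regression with predetermined controls. We write
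$$\zeta_{i,t}:=T_{i,t}-p_t(X_{i,t}),\qquad \epsilon_{i,t}:=U_{i,t}-g_t(X_{i,t}).$$

**Assumption 2 (Noisy feedback).** Given $\mathcal F_{i-1}$, each $X_{i,t}$ has a density with values in $[1/\Gamma,\Gamma]$.

This density may otherwise be any function of the past. It need not be smooth, and it may change at every episode.

Let $\mathcal H^s(L)$ be the class of functions on $[0,1]^d$ whose derivatives of order at most $\lceil s\rceil-1$ are bounded by $L$, and whose derivatives of order $\lceil s\rceil-1$ are Hölder continuous with exponent $s-\lceil s\rceil+1$ and constant $L$.

**Assumption 3 (Regularity).** Every coordinate of $p_t$ lies in $\mathcal H^\alpha(L)$, and $g_t\in\mathcal H^\beta(L)$. All coordinates of $T_{i,t}$, $Y_i$ and $\psi_t^*$ are bounded by $H$. Moreover, $\mathbb E[\zeta_{i,t}\zeta_{i,t}'\mid\mathcal F_{i-1}]\succeq\lambda I$.

Fix $d,m,r$, together with $\alpha,\beta,L>0$, $\Gamma>1$, $H\ge1$ and $\lambda\in(0,1)$. Constants $c,C$ depend only on fixed quantities. Let $\mathcal P_n$ be the set of laws of $n$ episodes that satisfy Assumptions 1–3. With $s_-=\min(\alpha,\beta)$ and $s_+=\max(\alpha,\beta)$, define
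$$\rho_0:=\frac{s_-}{d+2\alpha+2\beta},\qquad \rho:=\frac{s_+}{d}+\rho_0=\frac{(\alpha+\beta)(d+2s_+)}{d(d+2\alpha+2\beta)},\qquad \delta_n:=n^{-\rho}(\log n)^{-\frac{\alpha+\beta}{d+2\alpha+2\beta}}.$$

**Theorem 1 (Minimax rate and root-$n$ threshold).**

(a) There is an estimator $\hat\psi$ such that, uniformly over $\mathcal P_n$,
$$\|\hat\psi-\psi^*\|_2=O_p(n^{-1/2}+n^{-\rho}).$$

(b) There is $c>0$ such that, for every stage $t$ and every coordinate $\theta$ of $\psi_t^*$,
$$\liminf_{n\to\infty}\ \inf_{\hat\theta}\ \sup_{P\in\mathcal P_n}P\left(|\hat\theta-\theta|\ge c\,(n^{-1/2}+\delta_n)\right)\ge\tfrac13 .$$
This remains true if the supremum is restricted to strictly stationary ergodic sequences of episodes.

Consequently, $\psi^*$ is uniformly estimable at the root-$n$ rate if and only if
$$\max(\alpha,\beta)\,(\alpha+\beta)\ \ge\ d^2/4 .$$

The last statement follows from (a) and (b), because $\rho\ge1/2$ rearranges to $4s_+(\alpha+\beta)\ge d^2$.

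**Where the exponent comes from.** Nuisance fits on $k$ cells have a product of biases of order $k^{-(\alpha+\beta)/d}$, and noise of order $\sqrt{k/n}$. With independent data the noise averages out, so $k$ can be close to $n$. Under feedback, later states can respond to this noise through their positions inside cubes of side $n^{-1/d}$, where the nuisance cannot be learned. If the estimator is arranged so that only the smoother nuisance is exposed in this way, the added bias is $\sqrt{k/n}\,n^{-s_+/d}$. The two biases balance at $n^{-\rho}$.

## 3 Our Approach: Forward–Backward $g$-Estimation

We first solve a generic problem. Consider variables $(X_i,A_i,R_i,S_i)$ adapted to $(\mathcal F_i)$, where $X_i$ satisfies Assumption 2 and $R_i,S_i$ are bounded. The weight $A_i\in[0,1]$ satisfies $\mathbb E[A_i\mid\mathcal F_{i-1},X_i]\ge a_0>0$. We say that $R$ *has regression function* $h$ if
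$$\mathbb E[R_i-A_ih(X_i)\mid\mathcal F_{i-1},X_i]=0\quad\text{for all } i.$$
For dynamic effects we take $A_i=1$. The weight is needed for average treatment effects.

### 3.1 A Reverse-Time Smoother

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2([0,1]^d)$. Let $V_j$ be the space of functions that are polynomials of degree at most $\lceil s_+\rceil$ on each dyadic cube of side $2^{-j}$. We call these the cubes of level $j$. Let $\Pi_j$ be the orthogonal projection onto $V_j$, with kernel $K_j$.

The function $K_j(x,\cdot)$ is supported on the level-$j$ cube containing $x$. Scaling and Taylor's theorem give, for a constant $\kappa\ge1$ and for $h\in\mathcal H^s(C)$ with $s\le s_+$,
$$K_j(x,x)=\|K_j(x,\cdot)\|^2\le\kappa2^{jd},\qquad\|h-\Pi_jh\|_\infty\le C2^{-js}.\tag{1}$$
Set $\gamma_j=1/(\kappa2^{jd})$. Fix an integer $M$ so large that $\vartheta:=\exp(-Ma_0/(2\kappa\Gamma))\le2^{-(s_++d+1)}$.

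> **Algorithm 1: The smoother $\mathrm{Sm}_I[R]$.**
>
> *Input:* an interval $I$ of $N$ consecutive episodes.
>
> 1. Let $j_*$ be the largest integer with $2M2^{j_*d}\le N$.
> 2. Give level $j_*$ to the first $M2^{j_*d}$ episodes, level $j_*-1$ to the next $M2^{(j_*-1)d}$, and so on down to level $0$. Discard the rest.
> 3. Start from $\tilde h=0$ and visit the retained episodes **from last to first**. At an episode $i$ of level $j$, update
> $$\tilde h\leftarrow\tilde h+\gamma_jK_j(X_i,\cdot)\,\big(R_i-A_i\tilde h(X_i)\big).$$
>
> *Return* $\tilde h\in V_{j_*}$.

The output is linear in $R$. It has of order $N$ parameters and is too noisy to be consistent. However, it is accurate against every test function chosen before $I$ begins.

**Lemma 2 (Accuracy against the past).** Let $\tilde h=\mathrm{Sm}_I[R]$, and let $\mathbb E_0$ denote expectation given all episodes before $I$. Let $Q$ be a dyadic cube of level $\ell\le j_*$ and put $k=2^{\ell d}$. Let $u\in V_{j_*}$ be supported on $Q$ and determined by the episodes before $I$.

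(a) For any bounded $R$,
$$\mathbb E_0\langle u,\tilde h\rangle^2\le C\|u\|^2/k,\qquad \mathbb E_0\sup_Q|\Pi_\ell\tilde h|^2\le C.$$

(b) If $R$ has regression function $h\in\mathcal H^s(C)$ with $s\le s_+$, then
$$\mathbb E_0\langle u,\tilde h-h\rangle^2\le C\|u\|^2\Big(\frac1N+\frac{N^{-2s/d}}k\Big),\qquad\mathbb E_0\sup_Q|\Pi_\ell\tilde h-h|^2\le C\Big(\frac kN+k^{-2s/d}\Big).$$

### 3.2 Cross-Fitting in the Order of Time

Suppose that $R$ has regression function $p$, the rougher nuisance, and $S$ has regression function $g$, the smoother one. We wish to approximate the doubly robust average
$$D^*:=\frac1n\sum_{i=1}^n\big\{R_ig(X_i)+S_ip(X_i)-A_ip(X_i)g(X_i)\big\},$$
which has the form studied by Robins et al. (2008) and Rotnitzky et al. (2021).

Each block of episodes needs both a past and a future, so we let the blocks shrink toward the ends of the sample. Put $b_j=\lfloor n2^{-j}\rfloor$. For $j\ge1$, form the blocks $(b_{j+1},b_j]$ and $(n-b_j,n-b_{j+1}]$, and give both the fold size $N=b_{j+2}$. Keep the blocks with $N\ge N_0$, where $N_0$ is a large constant.

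These blocks are disjoint and cover all but $O(1)$ episodes. Each block $B$ satisfies $N\le|B|\le4N$, and has at least $N$ episodes before it and $2N$ after it.

> **Algorithm 2: Forward–backward cross-fitting.**
>
> For each block $B$, with fold size $N$:
>
> 1. Take intervals $I_1,I_2,I_3$ of length $N$ such that $I_1,B,I_2,I_3$ are consecutive in this order.
> 2. Let $\ell$ be the largest level with $k:=2^{\ell d}\le N^{1-2\rho_0}$. The constant $N_0$ ensures that $\ell\le j_*$.
> 3. Compute $\hat p=\Pi_\ell\mathrm{Sm}_{I_1}[R]$, $\check p=\Pi_\ell\mathrm{Sm}_{I_2}[R]$, $\tilde g=\mathrm{Sm}_{I_3}[S]$ and $\hat g=\Pi_\ell\tilde g$.
>
> *Return*, with the fits of block $B$ evaluated at $X_i$,
> $$\hat D=\frac1n\sum_B\sum_{i\in B}\big\{R_i\hat g+S_i\hat p-A_i\hat p\hat g+A_i(\check p-\hat p)(\tilde g-\hat g)\big\}.$$

When $A_i=1$, we also use the corresponding residual covariance, which is bilinear in $(R,S)$:
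$$\hat C(R,S):=\frac1n\sum_B\sum_{i\in B}\big\{(R_i-\hat p)(S_i-\hat g)-(\check p-\hat p)(\tilde g-\hat g)\big\}.$$
We write $W=O_2(a)$ if $\mathbb EW^2\le Ca^2$.

**Proposition 3 (Remainder bounds).** Let (R) be the hypothesis that $R$ has a regression function $p\in\mathcal H^{s_-}(C)$. Let (S) be the hypothesis that $S$ has a regression function $g\in\mathcal H^{s_+}(C)$. Write $\xi_i=R_i-A_ip(X_i)$ and $\varepsilon_i=S_i-A_ig(X_i)$.

(a) Under (R) and (S), $\hat D-D^*=O_2(n^{-\rho}+n^{-1/2-\rho_0})$. If $A_i=1$, the same bound holds for $\hat C(R,S)-\frac1n\sum_i\xi_i\varepsilon_i$.

(b) Under (R) alone, with $A_i=1$, $\ \hat C(R,S)=\frac1n\sum_i\xi_iS_i+O_2(n^{-\rho_0})$.

(c) Under (S) alone, with $A_i=1$, $\ \hat C(R,S)=\frac1n\sum_iR_i\varepsilon_i+O_2(n^{-\rho_0})$.

### 3.3 Estimation Rates and Normality

We return to the dynamic model. For a stage $t$ and a scalar sequence $W=(W_i)$, define $\mathcal M_t[W]\in\mathbb R^r$ using the covariates $X_{i,t}$. Its $a$-th coordinate is $\hat C(T_{\cdot,t,a},W)$ if $\alpha\le\beta$, and $\hat C(W,T_{\cdot,t,a})$ otherwise. The estimator $\hat\psi$ solves the peeling equations
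$$\mathcal M_t\Big[Y-\sum_{j\ge t}\hat\psi_j'T_{\cdot,j}\Big]=0,\qquad t=m,\dots,1.\tag{2}$$
This is a block triangular linear system. We call its matrix $\hat J$, and set $\hat\psi=0$ if $\hat J$ is singular.

Let $\Psi_i=(\zeta_{i,t}\epsilon_{i,t})_{t\le m}$ be the oracle score. Let $J_n$ be the matrix with blocks $1\{t\le j\}\frac1n\sum_i\zeta_{i,t}T_{i,j}'$, and let $\Sigma_n=\frac1n\sum_i\Psi_i\Psi_i'$.

To estimate $\Sigma_n$, residualize the treatments and the estimated peeled outcomes on each block by $\Pi_\ell\mathrm{Sm}_{I_1}$. Clip the residuals at $\pm2(H+mrH^2)$, multiply them to form $\hat\Psi_i$, and set $\hat\Sigma=\frac1n\sum_B\sum_{i\in B}\hat\Psi_i\hat\Psi_i'$.

**Theorem 4 (Rates and inference).** The solution of (2) satisfies Theorem 1(a). If $\max(\alpha,\beta)(\alpha+\beta)>d^2/4$, then uniformly over $\mathcal P_n$,
$$\sqrt n(\hat\psi-\psi^*)=J_n^{-1}\frac1{\sqrt n}\sum_{i=1}^n\Psi_i+o_p(1).\tag{3}$$
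Suppose further that, along a sequence of laws in $\mathcal P_n$, we have $J_n-\bar J_n\to_p0$ and $\Sigma_n-\bar\Sigma_n\to_p0$ for nonrandom matrices with $\bar\Sigma_n\succeq cI$. Then, with $\hat V=\hat J^{-1}\hat\Sigma(\hat J^{-1})'$ and any fixed $v\ne0$,
$$\frac{\sqrt n\,v'(\hat\psi-\psi^*)}{\sqrt{v'\hat Vv}}\to_dN(0,1).$$

**Oracle equivalence.** The leading term of (3) is exactly the scaled error of the $g$-estimator that knows $p_t$ and $g_t$. The expansion needs no stability condition. The last hypothesis serves only to give that oracle a normal limit. We also need no model for the mean of later treatments given the current state.

**Computation.** Each update in Algorithm 1 touches one cube. The changes of level and the projections cost $O(N)$ per fold, so the total cost is $O(n)$.

### 3.4 Generalization to Average Treatment Effects

Take $m=1$, $T_i\in\{0,1\}$ and $|Y_i|\le H$, and keep Assumption 2. In place of Assumptions 1 and 3, suppose that for a fixed $a_0\in(0,1/2)$,
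$$\Pr(T_i=1\mid\mathcal F_{i-1},X_i)=\pi(X_i)\in[a_0,1-a_0],\qquad\mathbb E[Y_i\mid\mathcal F_{i-1},X_i,T_i]=\mu_{T_i}(X_i),$$
where $\pi-\frac12\in\mathcal H^\alpha(L)$ and $\mu_0,\mu_1\in\mathcal H^\beta(L)$. The target is $\tau_n=\frac1n\sum_i(\mu_1-\mu_0)(X_i)$.

**Corollary 5.** Both bounds of Theorem 1 hold for $\tau_n$, and hence so does the threshold. Strictly above the threshold, there is an estimator within $o_p(n^{-1/2})$ of the augmented inverse propensity estimator that knows $\pi,\mu_0,\mu_1$.

## 4 Feedback Can Imitate a Randomized Experiment

Let $m=r=1$ and $T_i,Y_i\in\{-1,1\}$. Let $\mathbb P_\delta$ be the law of $n$ i.i.d. episodes in which $X$ is uniform and independent of $(T,Y)$, and
$$\Pr(T=a,Y=y)=(1+\delta ay)/4.$$
This is a completely randomized experiment with effect $\delta$ and $p=g=0$.

**Theorem 6 (Indistinguishability).** For all large $n$ there are $\delta\in[c\delta_n,C\delta_n]$ and finitely many laws in $\mathcal P_n$, all with $\psi^*=0$, whose uniform mixture is within $o(1)$ of $\mathbb P_\delta$ in total variation. Under each of these laws, $T_i$ and $Y_i$ are independent given $(\mathcal F_{i-1},X_i)$, and $\|p\|_\infty+\|g\|_\infty=o(1)$.

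The proof has two steps. Let $f_i(x),\mu_i^T(x),\mu_i^Y(x)$ be measurable functions of $x$ and the first $i-1$ episodes. We write $\mathbb Q(f,\mu^T,\mu^Y)$ for the law in which $X_i$ has conditional density $f_i$, and then $T_i,Y_i$ are independent signs with means $\mu_i^T(X_i),\mu_i^Y(X_i)$.

The first step shows that feedback can simulate any small history-dependent shift of a regression function, although the function itself never changes.

**Lemma 7 (Simulating a predictable shift).** Fix $s>0$ and $\eta\in(0,1/2]$. There is $c_1>0$ such that the following holds for large $n$. Suppose that $f_i\le2$ and $|\mu_i^Y-g_0|\le c_1n^{-s/d}$ for a fixed function $g_0$ with $|g_0|\le1/4$. Then $\mathbb Q(f,\mu^T,\mu^Y)$ is within $o(1)$ in total variation of a uniform mixture of laws $\mathbb Q(f^\sigma,\mu^T,g_0+h_\sigma)$, where
$$e^{-\eta}f_i\le f_i^\sigma\le e^\eta f_i,\qquad h_\sigma\in\mathcal H^s(L/2),\qquad\|h_\sigma\|_\infty\le Cn^{-s/d}.$$
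The $o(1)$ term is uniform in $f,\mu^T,\mu^Y,g_0$. The same holds with $T$ and $Y$ exchanged.

The second step shows that such shifts can conceal a much larger confounding signal.

**Lemma 8 (Concealing a confounder).** Fix $c_1>0$. For large $n$ there is $\delta\in[c\delta_n,C\delta_n]$ such that $\mathbb P_\delta$ is within $o(1)$ in total variation of a uniform mixture of laws $\mathbb Q(1,\mu^{T,\omega},\mu^{Y,\omega})$ with
$$|\mu_i^{T,\omega}-p_\omega|\le c_1n^{-\alpha/d},\qquad|\mu_i^{Y,\omega}-g_\omega|\le c_1n^{-\beta/d}.$$
Here $p_\omega\in\mathcal H^\alpha(L/2)$ and $g_\omega\in\mathcal H^\beta(L/2)$ are fixed functions with supremum norm $o(1)$.

**No adaptation to independence.** A confidence interval with coverage $1-a$ over $\mathcal P_n$ must contain both $0$ and $\delta$ with $\mathbb P_\delta$-probability at least $1-2a-o(1)$. Below the threshold, it is therefore polynomially longer than $n^{-1/2}$ even on an i.i.d. randomized experiment.

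**What remains open.** Below the threshold, our bounds differ by a power of $\log n$ smaller than $1/2$. At the threshold we prove the root-$n$ rate but not the expansion (3). The estimator is tuned with $\alpha,\beta,\Gamma$, and its analysis uses both density bounds and a fixed horizon $m$.

## Appendix A. Omitted Proofs from Section 3

### A.1 Proof of Lemma 2

Number the retained episodes $1,\dots,N'$ in time order, and let $j(i)$ be the level of episode $i$. Set $j(N'+1)=-1$ and $\Pi_{-1}=0$. Let $h_i\in V_{j(i)}$ be the iterate just after episode $i$ is processed, so that $h_{N'+1}=0$ and $h_1=\tilde h$.

**The adjoint recursion.** Starting from $u_1=u$, define forward in time
$$v_i=\gamma_{j(i)}u_i(X_i),\qquad u_i^+=u_i-v_iA_iK_{j(i)}(X_i,\cdot),\qquad u_{i+1}=\Pi_{j(i+1)}u_i^+ .$$
Then $u_i\in V_{j(i)}$ is $\mathcal F_{i-1}$-measurable, and $v_i$ is a function of $(\mathcal F_{i-1},X_i)$. Since $h_{i+1}\in V_{j(i+1)}\subseteq V_{j(i)}$, the reproducing property gives
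$$\langle u_i,h_i\rangle=\langle u_i,h_{i+1}\rangle+v_i\big(R_i-A_ih_{i+1}(X_i)\big)=v_iR_i+\langle u_{i+1},h_{i+1}\rangle .$$
Hence $\langle u,\tilde h\rangle=\sum_iv_iR_i$.

We also have $\langle u_i-u_i^+,h\rangle=v_iA_i(\Pi_{j(i)}h)(X_i)$. Moreover, $u_{i+1}=u_i^+$ unless $i$ is the last episode $i_j$ of some level $j$. Telescoping yields
$$\langle u,\tilde h-h\rangle=\sum_iv_i\big(R_i-A_ih(X_i)\big)+\sum_iv_iA_i(h-\Pi_{j(i)}h)(X_i)-\sum_{j=0}^{j_*}\langle u_{i_j}^+,h-\Pi_{j-1}h\rangle.\tag{4}$$

**Contraction.** Since $\gamma_jK_j(x,x)\le1$ and $A_i\in[0,1]$,
$$\|u_{i+1}\|^2\le\|u_i^+\|^2\le\|u_i\|^2-\gamma_{j(i)}A_iu_i(X_i)^2 .$$
So $\|u_i\|$ never increases, and the lower density bound gives
$$\mathbb E\big[\|u_{i+1}\|^2\mid\mathcal F_{i-1}\big]\le(1-\gamma_{j(i)}a_0/\Gamma)\|u_i\|^2.$$
Let $e_j$ be the value of $\|u_i\|$ at the first episode of level $j$. That level has $M/(\kappa\gamma_j)$ episodes, so
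$$\mathbb E_0e_j^2\le\vartheta^{2(j_*-j)}\|u\|^2 .$$

**Size of the weights.** Let $Q_j=Q$ for $j\ge\ell$, and let $Q_j$ be the level-$j$ cube containing $Q$ for $j<\ell$. By induction, $u_i$ and $u_i^+$ are supported on $Q_{j(i)}$. The volumes satisfy $\gamma_j\le|Q_j|\le2^{(j_*-j)d}/k$.

For an episode of level $j$, the upper density bound gives
$$\mathbb E[v_i^2\mid\mathcal F_{i-1}]\le\Gamma\gamma_j^2e_j^2,\qquad\mathbb E\big[|v_i|\mid\mathcal F_{i-1}\big]\le\Gamma\gamma_j|Q_j|^{1/2}e_j .$$
The first inequality, with $2^d\vartheta^2\le1/4$, implies
$$\mathbb E_0\sum_iv_i^2\le C\sum_j\gamma_j\vartheta^{2(j_*-j)}\|u\|^2\le C\|u\|^2/N.\tag{5}$$

Let $w_j=\sum_{i:j(i)=j}|v_i|$. Its predictable part is at most $C|Q_j|^{1/2}e_j$. Its martingale part has second moment at most $C\gamma_j\mathbb E_0e_j^2$. Therefore
$$\Big(\mathbb E_0\big(w_j+|Q_j|^{1/2}e_j\big)^2\Big)^{1/2}\le Ck^{-1/2}(2^{d/2}\vartheta)^{j_*-j}\|u\|.\tag{6}$$

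**Concluding.** For bounded $R$ we have $|\langle u,\tilde h\rangle|\le C\sum_jw_j$, so (6) gives the first claim of (a).

In case (b), the first sum in (4) is a martingale, with second moment at most $C\|u\|^2/N$ by (5). By (1), the other two sums are together at most $C\sum_j2^{-js}(w_j+|Q_j|^{1/2}e_j)$. By (6) and $2^{s+d/2}\vartheta\le1/2$, this has root mean square at most $Ck^{-1/2}N^{-s/d}\|u\|$. This proves the first claim of (b).

Finally, let $(\varphi_a)$ be an orthonormal basis of the functions in $V_\ell$ supported on $Q$. It has boundedly many elements. For any $F\in L^2$, (1) gives
$$\sup_Q|\Pi_\ell F|^2\le\kappa k\sum_a\langle\varphi_a,F\rangle^2.$$
Taking $F=\tilde h$ gives the second claim of (a). Taking $F=\tilde h-h$, and using (1) and $k\le N$, gives the second claim of (b). ∎

### A.2 Proof of Proposition 3

Fix a block $B$ with fold size $N$, and let $\mathbb E_B$ denote the average over $i\in B$. Functions inside $\mathbb E_B$ are evaluated at $X_i$. The choice $k\asymp N^{1-2\rho_0}=N^{(d+2s_+)/(d+2\alpha+2\beta)}$ gives
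$$\sqrt{k/N}+k^{-s_-/d}+k^{-s_+/d}\le CN^{-\rho_0},\qquad k^{-(\alpha+\beta)/d}\asymp N^{-\rho}=N^{-\rho_0}N^{-s_+/d}.\tag{7}$$

**An empirical seminorm.** For a cube $Q$ of level $j_*$, let $n_Q$ count the $i\in B$ with $X_i\in Q$. Define
$$[F]^2:=2^{j_*d}\sum_Q\Big(\frac{n_Q}{|B|}\Big)^2\sup_QF^2 .$$
For any bounded coefficients $c_i$ and any $j\le j_*$,
$$\mathbb E_B|F|\le[F],\qquad\big\|\mathbb E_B\{c\,F\,K_j(X,\cdot)\}\big\|\le C[F].\tag{8}$$
The first bound is Cauchy–Schwarz. For $j=j_*$, the second follows cube by cube from (1). For smaller $j$, apply the contraction $\Pi_j$.

Given the episodes before $B$, the count $n_Q$ is stochastically dominated by $\mathrm{Bin}(|B|,\min\{1,\Gamma2^{-j_*d}\})$. Its conditional second moment is therefore bounded. In particular, $[F]=O_2(\|F\|_\infty)$ for deterministic $F$.

To bound the seminorm of $\hat p$, first condition on the episodes before $B$ to bound the counts, and then use Lemma 2. For $\check p$, first condition on the episodes before $I_2$ and use Lemma 2, and then bound the counts. With (7), this gives
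$$[\hat p]+[\check p]=O_2(1)\ \text{ always},\qquad[\hat p-p]+[\check p-p]=O_2(N^{-\rho_0})\ \text{ under (R)}.\tag{9}$$

**The last fold enters through one test function.** Let $e=\check p-\hat p$ and
$$u=\mathbb E_B\big\{(R-A\hat p)K_\ell(X,\cdot)+Ae\,(K_{j_*}-K_\ell)(X,\cdot)\big\}\in V_{j_*}.$$
This function is determined before $I_3$ begins. The block averages of the summands of $\hat D$ and $\hat C$ are
$$\hat D_B=\mathbb E_B\{S\hat p\}+\langle u,\tilde g\rangle,\qquad\hat C_B=\mathbb E_B\{(R-\hat p)S\}-\langle u,\tilde g\rangle .$$

By (8) and (9), $\|u\|=O_2(1)$ always. Under (R), write $R-A\hat p=\xi+A(p-\hat p)$. The term $\mathbb E_B\{\xi K_\ell(X,\cdot)\}$ is an average of $L^2$-valued martingale differences, so its norm is $O_2(\sqrt{k/N})$. Hence
$$\|u\|=O_2(N^{-\rho_0})\quad\text{under (R)}.\tag{10}$$
Below, we apply the inner product bounds of Lemma 2 with the cube $[0,1]^d$.

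**Part (a).** Let $g^\perp=g-\Pi_\ell g$, and let $D_B^*$ be the block average of the summands of $D^*$. We have
$$\langle u,g\rangle=\mathbb E_B\big\{(R-A\hat p)\Pi_\ell g+Ae(\Pi_{j_*}g-\Pi_\ell g)\big\},\qquad Ae-(R-A\hat p)=A(\check p-p)-\xi.$$
Substituting these identities and $S=\varepsilon+Ag$ gives
$$\hat D_B-D_B^*=\mathbb E_B\{\varepsilon(\hat p-p)-\xi g^\perp\}+\mathbb E_B\{A(\check p-p)g^\perp\}-\mathbb E_B\{Ae(g-\Pi_{j_*}g)\}+\langle u,\tilde g-g\rangle .$$

The first term is an average of martingale differences, since $\hat p$ is determined before $B$. By Lemma 2(b), Assumption 2 and (7), it is $O_2(N^{-1/2-\rho_0})$.

For the second term, put $u'=\mathbb E_B\{Ag^\perp K_\ell(X,\cdot)\}$. This function is determined before $I_2$, and $\|u'\|=O_2(k^{-s_+/d})$ by (8). The term equals
$$\langle u',\mathrm{Sm}_{I_2}[R]-p\rangle-\mathbb E_B\{A(p-\Pi_\ell p)g^\perp\}.$$
By Lemma 2(b), (1) and (7), this is
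$$O_2\big(k^{-s_+/d}(N^{-1/2}+N^{-s_-/d})+k^{-(\alpha+\beta)/d}\big)=O_2(N^{-1/2-\rho_0}+N^{-\rho}).$$

The third term is at most $CN^{-s_+/d}[e]=O_2(N^{-\rho})$. By Lemma 2(b) and (10), the fourth term is $O_2(N^{-\rho_0}(N^{-1/2}+N^{-s_+/d}))$. Altogether,
$$\hat D_B-D_B^*=O_2(N^{-\rho}+N^{-1/2-\rho_0}).$$
When $A=1$, we have $\hat C_B-\mathbb E_B\{\xi\varepsilon\}=D_B^*-\hat D_B$, so the same bound applies.

**Part (b).** Here
$$\hat C_B-\mathbb E_B\{\xi S\}=\mathbb E_B\{(p-\hat p)S\}-\langle u,\tilde g\rangle.$$
This is $O_2(N^{-\rho_0})$ by (8)–(10) and Lemma 2(a).

**Part (c).** Here
$$\hat C_B-\mathbb E_B\{R\varepsilon\}=-\mathbb E_B\{\hat p\varepsilon\}+\mathbb E_B\big\{(R-\hat p)g^\perp-e(\Pi_{j_*}g-\Pi_\ell g)\big\}-\langle u,\tilde g-g\rangle .$$
The first term is a martingale average of order $O_2(N^{-1/2})$. The second is $O_2(k^{-s_+/d})$ by (8) and (9). The third is $O_2(N^{-1/2}+N^{-s_+/d})$ by Lemma 2(b). Their sum is $O_2(N^{-\rho_0})$.

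**Summing over blocks.** In each part the block error is $O_2(N^{-a})$, with $a=\min(\rho,1/2+\rho_0)$ or $a=\rho_0$. Since $\rho_0<1/4$, we have $a<3/4$. By Minkowski's inequality, the total error has root mean square at most
$$C\sum_{j\ge1}2^{-j}(n2^{-j})^{-a}+C/n\le Cn^{-a}.$$
The term $C/n$ accounts for the episodes outside all blocks. ∎

### A.3 Proof of Theorem 4

By Assumption 1, each coordinate of $T_{\cdot,t}$ has a regression function of smoothness $\alpha$, and $U_{\cdot,t}$ has one of smoothness $\beta$.

**The Jacobian.** Proposition 3(b), or 3(c) if $\alpha>\beta$, gives $\hat J-J_n=O_p(n^{-\rho_0})$. The $t$-th diagonal block of $J_n$ is
$$\frac1n\sum_i\mathbb E[\zeta_{i,t}\zeta_{i,t}'\mid\mathcal F_{i-1}]\succeq\lambda I$$
plus an average of bounded martingale differences. The other blocks are bounded. By triangularity, $\|J_n^{-1}\|$ and $\|\hat J^{-1}\|$ are at most $C$ with probability tending to one, uniformly over $\mathcal P_n$.

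**The expansion.** On that event, linearity and Proposition 3(a) give
$$\hat J(\hat\psi-\psi^*)=\big(\mathcal M_t[U_{\cdot,t}]\big)_{t\le m}=\frac1n\sum_i\Psi_i+O_p(n^{-\rho}+n^{-1/2-\rho_0}).$$
The $\Psi_i$ are bounded martingale differences, so their average is $O_p(n^{-1/2})$. This proves Theorem 1(a). It also proves (3) when $\rho>1/2$.

**Inference.** By linearity, the fitted peeled outcome is the fit of $U_{\cdot,t}$ plus a combination of fits of treatments, with coefficients taken from $\psi^*-\hat\psi$. Lemma 2(b) controls the fits of $U_{\cdot,t}$ and $T_{\cdot,t}$, and Lemma 2(a) controls the others. Clipping can only move a residual toward its true value. Hence
$$\frac1n\sum_B\sum_{i\in B}\|\hat\Psi_i-\Psi_i\|_2=O_p\big(n^{-\rho_0}+\|\hat\psi-\psi^*\|_2\big),$$
and boundedness gives $\hat\Sigma-\Sigma_n\to_p0$.

Every subsequence has a further subsequence on which $\bar J_n$ converges to an invertible matrix and $\bar\Sigma_n$ to a positive definite one. We use the following case of the theorem of McLeish (1974). If a martingale difference array is bounded by $Cn^{-1/2}$ and its sum of squares converges in probability to a constant $\sigma^2>0$, then its sum converges to $N(0,\sigma^2)$. Apply this to linear combinations of $\Psi_i/\sqrt n$, and conclude by (3) and Slutsky's lemma. ∎

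### A.4 Proof of the Upper Bound in Corollary 5

With weight $A_i=T_i$, the responses $1$ and $T_iY_i$ have regression functions $1/\pi\in\mathcal H^\alpha(C)$ and $\mu_1$. Let $R$ be the response with the rougher regression function, and let $S$ be the other. The average $D^*$ is symmetric in the two, and equals
$$\frac1n\sum_i\Big\{\mu_1(X_i)+\frac{T_i}{\pi(X_i)}\big(Y_i-\mu_1(X_i)\big)\Big\}.$$
Repeat with $A_i=1-T_i$ and subtract. The result is the oracle augmented inverse propensity estimator, which equals $\tau_n$ plus an average of bounded martingale differences. Proposition 3(a) gives both the rate and the oracle equivalence. ∎

## Appendix B. Omitted Proofs from Section 4

Fix a smooth $\phi\ge0$ that vanishes outside $(-1,1)^d$ and satisfies $\sum_{z\in\mathbb Z^d}\phi(x-z)^2=1$. For an integer $q\ge1$ and $z\in\{0,\dots,q\}^d$, let
$$\phi_z(x)=\phi(qx-z),\qquad\mathcal N(x)=\{z:\phi_z(x)\ne0\}.$$
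On $[0,1]^d$ we have $\sum_z\phi_z^2=1$ and $|\mathcal N(x)|\le2^d$. The set $\{x:z\in\mathcal N(x)\}$ has volume at most $(2/q)^d$. For any choice of signs, $\sum_z\pm\phi_z$ and $\sum_z\pm\phi_z^2$ belong to $\mathcal H^s(C_sq^s)$.

We use the following coupling fact twice. Suppose that two sequential experiments have the same conditional law for the next step whenever the record so far belongs to a set of *active* records. Then their total variation distance is at most the probability, under either experiment, that some step starts from an inactive record.

### B.1 Proof of Lemma 7

Set $\theta=2^{-d-3}\eta$, and let $q$ be the smallest integer with $q^d\ge24\cdot2^dn/\theta$. For a vector of signs $\sigma=(\sigma_z)$, define
$$G_\sigma=\sum_z\sigma_z\phi_z^2,\qquad h_\sigma=aG_\sigma,\qquad a=\frac{L}{2C_sq^s}\asymp n^{-s/d}.$$
Then $|G_\sigma|\le1$ and $h_\sigma\in\mathcal H^s(L/2)$. Choose $c_1$ so that $c_1n^{-s/d}\le a\tanh(\theta/2)$ for all $n$. Put $V=\lceil\log n\rceil$, and take $n$ so large that $a\le1/4$ and $4aV\le\theta/2$.

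**An auxiliary experiment.** Draw $\sigma$ uniformly and proceed in rounds until $n$ episodes have been produced. Each round outputs either a blank or the next episode, and the *record* is the list of outputs. Before a round, let $\pi$ be the posterior of $\sigma$ given the record, and let $i$ be the index of the next episode. We also keep numbers $y_z\in[-\theta,\theta]$, initially zero, which are determined by the record.

A round is *active* if it is among the first $3n$ rounds, and each $z$ has belonged to $\mathcal N(X_j)$ for fewer than $V$ earlier episodes $j$. In an active round, define for $y\in[-\theta,\theta]$
$$w_y(x,\sigma)=\frac{\exp\big(\sum_{z\in\mathcal N(x)}(y-y_z)\sigma_z\big)}{\mathbb E_\pi\exp\big(\sum_{z\in\mathcal N(x)}(y-y_z)\sigma_z\big)}\in[e^{-\eta/2},e^{\eta/2}].$$
Let $y(x)$ be the smallest solution $y\in[-\theta,\theta]$ of
$$\mathbb E_\pi\big[w_y(x,\sigma)h_\sigma(x)\big]=\mu_i^Y(x)-g_0(x),\tag{11}$$
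and put $w(x,\sigma)=w_{y(x)}(x,\sigma)$. We show below that a solution exists. The left side is continuous in $y$, so the smallest solution is measurable. In an inactive round, put $w=1$.

Given $\sigma$, the round outputs $X_i=x$ with sub-probability density $\frac12f_i(x)w(x,\sigma)$. It then draws independent signs $T_i,Y_i$ with means $\mu_i^T(x)$ and $(g_0+h_\sigma)(x)$. If the round is active, it resets $y_z\leftarrow y(x)$ for every $z\in\mathcal N(x)$. With the remaining probability $1-Z(\sigma)/2$, the round outputs a blank, where
$$Z(\sigma)=\int f_i(x)w(x,\sigma)\,dx\in[e^{-\eta/2},e^{\eta/2}]\subset[0,3/2].$$

**Equation (11) is solvable.** We argue by induction over active rounds. The factors $w(X_j,\sigma)$ in the likelihood telescope, because each one replaces the old values $y_z$ by the new ones. Hence
$$\pi(\sigma)\propto\exp\Big(\sum_zy_z\sigma_z+F(\sigma)\Big),$$
where
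$$F(\sigma)=\sum_{\text{earlier blanks}}\log\big(1-Z(\sigma)/2\big)+\sum_{j<i}\log\big(1+Y_j(g_0+h_\sigma)(X_j)\big),$$
and each blank contributes the function $Z$ of its own round.

Flip one sign $\sigma_z$. This changes $w(x,\sigma)$ by at most $1$, and only where $z\in\mathcal N(x)$. So each $Z(\sigma)$ changes by at most $2(2/q)^d$, and each term of the first sum by at most $4(2/q)^d$. The first sum therefore changes by at most $12n(2/q)^d\le\theta/2$. In the second sum at most $V$ terms change, each by at most $4a$. In total, $F$ changes by at most $\theta$.

The probability vector $\pi(\sigma)w_y(x,\sigma)$ has the same form as $\pi$, with $y_z$ replaced by $y$ for $z\in\mathcal N(x)$. Take $y=\theta$. For $z\in\mathcal N(x)$, the log-odds of $\sigma_z=1$ given all other signs are then at least $2\theta-\theta=\theta$. So $\sigma_z$ has mean at least $\tanh(\theta/2)$.

Since $\sum_z\phi_z^2=1$, the left side of (11) is at least $a\tanh(\theta/2)$ at $y=\theta$. By the same argument it is at most $-a\tanh(\theta/2)$ at $y=-\theta$. The right side lies between these values, so the intermediate value theorem gives a solution.

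**The law given $\sigma$.** Condition on the record up to episode $i-1$, and sum over the number of blanks that follow. The density of $X_i$ is a convex combination of densities $f_iw(\cdot,\sigma)/Z(\sigma)$, each between $e^{-\eta}f_i$ and $e^\eta f_i$. Given the record and $X_i$, the signs $T_i,Y_i$ are independent with means $\mu_i^T(X_i)$ and $(g_0+h_\sigma)(X_i)$.

These bounds and means do not involve the blanks, so they persist when we condition on the earlier episodes alone. The episodes thus have a law $\mathbb Q(f^\sigma,\mu^T,g_0+h_\sigma)$ of the required form.

**The mixture.** Average over $\sigma$ in an active round. Since $\mathbb E_\pi w(x,\sigma)=1$, a blank has probability exactly $1/2$, and otherwise $X_i$ has density $f_i$. By (11), $T_i$ and $Y_i$ are then independent with means $\mu_i^T(X_i)$ and $\mu_i^Y(X_i)$.

This is the transition law of a reference experiment that draws episodes from $\mathbb Q(f,\mu^T,\mu^Y)$ and inserts blanks by independent fair coins. In that experiment, each episode has $z\in\mathcal N(X_i)$ with conditional probability at most $2(2/q)^d\le1/n$. By the coupling fact, the total variation distance is at most
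$$\Pr\big(\mathrm{Bin}(3n,\tfrac12)<n\big)+\frac{(q+1)^d}{V!}=o(1).$$
The definition of $\mathbb Q$ is symmetric in $T$ and $Y$, which gives the last claim. ∎

### B.2 Proof of Lemma 8

Let $q$ be the smallest integer such that
$$k:=q^d\ge C_2\big(n^{d+2s_+}(\log n)^d\big)^{1/(d+2\alpha+2\beta)},$$
where the constant $C_2$ is chosen below. Both $k$ and $n/k$ grow polynomially in $n$. For a vector of signs $\omega=(\omega_z)$, let
$$\Lambda_\omega=\sum_z\omega_z\phi_z,\qquad p_\omega=a_1\Lambda_\omega,\qquad g_\omega=a_2\Lambda_\omega,\qquad a_1=c_0k^{-\alpha/d},\qquad a_2=c_0k^{-\beta/d}.$$
Here $c_0$ is small enough that both Hölder radii are at most $L/2$. Put
$$\delta=a_1a_2\asymp\delta_n,\qquad a=\max(a_1,a_2),\qquad\Delta=C_1a\sqrt{n\log n/k},$$
where $C_1$ is a large constant depending only on $d$. The definition of $k$ gives
$$\Delta\le C_1c_0\,C_2^{-1/2-(\alpha+\beta)/d}\,(k/n)^{s_+/d}=o(1).\tag{12}$$

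**Construction.** Draw $\omega$ uniformly, and let $\pi_i$ be its posterior given the first $i-1$ episodes. Write $\omega^z$ for $\omega$ with sign $z$ flipped. Step $i$ is *active* if
$$\big|\log\big(\pi_j(\omega)/\pi_j(\omega^z)\big)\big|\le\Delta\quad\text{for all }j\le i,\ \omega,\ z.$$
Define recursively
$$W_i^\omega(x)=\frac{\Lambda_\omega(x)-\mathbb E_{\pi_i}\Lambda(x)}{\sqrt{\mathrm{Var}_{\pi_i}\Lambda(x)}}\ \text{ at active steps},\qquad W_i^\omega=\Lambda_\omega\ \text{ otherwise},$$
and set $\mu_i^{T,\omega}=a_1W_i^\omega$ and $\mu_i^{Y,\omega}=a_2W_i^\omega$.

**The shifts are small.** At an active step, the posterior mean of any sign given all the others is at most $\Delta/2$ in absolute value. Hence $|\mathbb E_{\pi_i}\omega_z|\le\Delta/2$, and $|\mathbb E_{\pi_i}\omega_z\omega_{z'}|\le\Delta/2$ for $z\ne z'$. Since $\sum_z\phi_z^2=1$ and at most $2^d$ terms are nonzero,
$$|\mathbb E_{\pi_i}\Lambda(x)|+|\mathbb E_{\pi_i}\Lambda(x)^2-1|\le2^d\Delta .$$
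So for large $n$, $W_i^\omega$ is well defined, and
$$|W_i^\omega-\Lambda_\omega|\le C_d\Delta,\qquad|W_i^\omega|\le2^{d/2}+1 .$$
By (12), we can choose $C_2$ so large that $c_0C_d\Delta\le c_1(k/n)^{s_+/d}$. Since $k\le n$, this gives $a_1C_d\Delta\le c_1n^{-\alpha/d}$ and $a_2C_d\Delta\le c_1n^{-\beta/d}$, as required.

**Active steps follow the randomized experiment.** At an active step, $W_i^\omega(x)$ has posterior mean $0$ and variance $1$. Under the mixture, $X_i$ is uniform and carries no information about $\omega$. Given $X_i=x$, the pair $(T_i,Y_i)$ equals $(t,y)$ with probability
$$\tfrac14\,\mathbb E_{\pi_i}\big[(1+a_1tW_i^\omega(x))(1+a_2yW_i^\omega(x))\big]=\tfrac14(1+\delta ty).$$
This is the transition law of $\mathbb P_\delta$. By the coupling fact, it remains to show that all $n$ steps are active with $\mathbb P_\delta$-probability $1-o(1)$.

**The posterior stays flat.** We have $\log(\pi_i(\omega)/\pi_i(\omega^z))=\sum_{j<i}D_j$, where
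$$D_j=\log\frac{(1+a_1T_jW_j^\omega(X_j))(1+a_2Y_jW_j^\omega(X_j))}{(1+a_1T_jW_j^{\omega^z}(X_j))(1+a_2Y_jW_j^{\omega^z}(X_j))}.$$
The variable $D_j$ vanishes unless $z\in\mathcal N(X_j)$, and $|D_j|\le Ca$. It depends on $\omega$ only through the at most $3^d$ signs $\omega_{z'}$ with $\|z'-z\|_\infty\le1$.

Under $\mathbb P_\delta$, both $T_j$ and $Y_j$ have mean zero given the past and $X_j$. Expanding the logarithms therefore gives
$$\big|\mathbb E[D_j\mid\mathcal F_{j-1}]\big|+\mathbb E[D_j^2\mid\mathcal F_{j-1}]\le Ca^2/k,$$
with $C$ depending only on $d$. The total drift is at most $Ca^2n/k=o(\Delta)$.

Freedman's (1975) inequality states that a martingale $(M_i)$ with $M_0=0$, increments bounded by $b$ and predictable variation at most $v$ satisfies
$$\Pr\big(\max_i|M_i|\ge x\big)\le2\exp\Big(-\frac{x^2}{2(v+bx)}\Big).$$
Apply it to the centered sums of the $D_j$, with $b=Ca$, $v=Ca^2n/k$ and $x=\Delta/2$. Since $n/k\ge\log n$ for large $n$, the bound is at most $2n^{-2}$ once $C_1$ is large enough. A union bound over the at most $(q+1)^d2^{3^d}=O(n)$ choices of $z$ and its neighboring signs completes the proof. ∎

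### B.3 Proof of Theorem 6

Choose $\eta\in(0,1/2]$ with $e^{2\eta}\le\Gamma$. Let $c_1$ be valid in Lemma 7 for both $s=\alpha$ and $s=\beta$, and take the mixture given by Lemma 8.

Apply Lemma 7 to the outcome mean of each component, with $s=\beta$ and $g_0=g_\omega$. The resulting state densities are at most $e^\eta\le2$. Now apply Lemma 7 to the treatment mean of each resulting law, with $s=\alpha$ and fixed function $p_\omega$. By the triangle inequality, the final mixture is within $o(1)$ of $\mathbb P_\delta$.

Each final component has the form $\mathbb Q(f,p,g)$, with $f_i\in[1/\Gamma,\Gamma]$ and with fixed functions $p\in\mathcal H^\alpha(L)$ and $g\in\mathcal H^\beta(L)$ of supremum norm $o(1)$. Conditional independence of $T_i$ and $Y_i$ gives Assumption 1 with $\psi^*=0$. The conditional treatment variance is $1-p^2$, which exceeds $\lambda$ for large $n$. So every component belongs to $\mathcal P_n$. ∎

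### B.4 Proof of Theorem 1(b) and of the Lower Bound in Corollary 5

We use Le Cam's bound. Suppose that the target equals $b$ under one law, and equals $0$ under every component of a mixture at total variation distance $\epsilon$ from that law. Then every estimator errs by at least $b/2$, with probability at least $(1-\epsilon)/2$, under one of these laws.

In the one-stage model we have two such pairs. Theorem 6 gives one with effect of order $\delta_n$ and distance $o(1)$. The laws $\mathbb P_0$ and $\mathbb P_\delta$ with $\delta=1/(4\sqrt n)$ give another, with distance at most $\frac12\sqrt{(1+\delta^2)^n-1}\le\frac14$. We use the pair with the larger effect.

**Embedding at stage $t$.** We transform each one-stage episode $(X^\circ,T^\circ,Y^\circ)$, with effect $\psi^\circ$ and nuisances $p,g$, using independent randomization. Set $X_j=X^\circ$ for $j\le t$. Set the chosen coordinate of $T_t$ equal to $T^\circ$, and let all other treatment coordinates at all stages be independent fair signs.

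If $t=m$, set $Y=Y^\circ$ and $c_3=1$. If $t<m$, draw $\bar X$ uniformly from the half cube $\{x:\operatorname{sign}(2x_1-1)=Y^\circ\}$, and set $X_j=\bar X$ for all $j>t$. Then draw a sign $Y$ with conditional mean $\bar g(\bar X)$, where $\bar g(x)=2c_3(2x_1-1)$ and $c_3\in(0,1/2]$ is small enough that $\bar g\in\mathcal H^\beta(L)$. In both cases, the mean of $Y$ given the one-stage episode is $c_3Y^\circ$.

Assumption 1 holds with effect $c_3\psi^\circ$ in the chosen coordinate and zero in all others. The baselines are $g_j=c_3g$ for $j\le t$ and $g_j=\bar g$ for $j>t$. The conditional density of $\bar X$ takes the values $1\pm\mathbb E[Y_i^\circ\mid\mathcal F_{i-1}]=1+o(1)$. So Assumptions 2 and 3 hold for large $n$. The transformation is the same under all hypotheses, so it does not increase total variation.

**Stationarity.** The transformed laws $\mathbb P_0$ and $\mathbb P_\delta$ are i.i.d. For the mixture, use Theorem 6 with $4n$ episodes, noting that $\delta_{4n}\asymp\delta_n$. For each transformed component, concatenate independent copies into a two-sided sequence, and apply an independent shift that is uniform on $\{0,\dots,4n-1\}$. The result is strictly stationary and ergodic.

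Assumptions 1–3 hold given the shift and the entire past. By averaging, they hold given the observed past. With probability at least $3/4$, the $n$ observed episodes lie within one copy. So the new mixture is within $1/4+o(1)$ of the i.i.d. law. Le Cam's bound gives an error probability of at least $3/8-o(1)$, which proves Theorem 1(b).

**Average treatment effects.** Recode $T$ as $(T+1)/2$ in the one-stage laws. For large $n$ they belong to the model of Section 3.4. We have $\tau_n=2\delta$ under $\mathbb P_\delta$, and $\tau_n=0$ under every component of the mixture. The same argument gives the lower bound in Corollary 5. ∎
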